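\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Uu}{\mathcal{U}}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\SF}[1][2n]{\mathbf{SF}_{#1}}

\begin{document}

\title[Recognising products of spheres]{Recognising products of spheres among semi-free Hamiltonian $S^1$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

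\begin{abstract}
A closed symplectic manifold of dimension at most six with a semi-free circle action and a non-empty finite fixed point set is known to be equivariantly symplectomorphic to a product of $2$-spheres. We decide what happens in higher dimensions. The statement holds in every dimension if the manifold has an invariant K\"ahler structure, and we prove Ilinskii's conjecture on complete varieties along the way. Without a K\"ahler structure it fails in every dimension $2n\ge 8$, even up to homotopy equivalence. Our examples realise an open dense set of the possible critical values. In dimension eight we show that no such example is monotone.
\end{abstract}

\maketitle

\section{Introduction.}

Let $(M,\om)$ be a closed connected symplectic manifold of dimension $2n$ with a symplectic circle action. We write $M\in\SF$ if the action is \textbf{semi-free}, meaning that every stabiliser is trivial or the whole circle, and its fixed point set is finite and non-empty. Such an action is Hamiltonian \cite{TW}. Its Hamiltonian, normalised to have minimum $0$, has exactly $n$ critical points of index $2$. We call their values
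\[
0<\la_1\le\dots\le\la_n
\]
the \textbf{sizes} of $M$. An \textbf{isomorphism} is an equivariant symplectomorphism. The basic example is the product $Y^n(\la)$ of $n$ spheres of areas $\la_1,\dots,\la_n$, rotated diagonally.

Gonz\'alez \cite[Theorem 1.7]{G2} proved that every $M\in\SF[6]$ is isomorphic to $Y^3(\la)$. Kessler and Wardenski \cite{KW} later corrected his gluing arguments, and their theorem covers this case. The case $n=2$ follows from Karshon's classification \cite{K}. Gonz\'alez asked whether the same holds for all $n$. The question is suggested by the work of Hattori \cite{Ha} and of Tolman and Weitsman \cite{TW}, who showed that $M$ has the ordinary and equivariant cohomology and Chern classes of the product. The quantum cohomology also agrees \cite{G1}. For $n\ge4$, however, even the homotopy type of $M$ was unknown.

In this paper we answer the question in every dimension. Our first result extends the six dimensional theorem to all K\"ahler manifolds.

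\begin{theorem}\label{t:kahler}
Let $M\in\SF$ have sizes $\la$. Then $M$ is isomorphic to $Y^n(\la)$ if and only if it admits an invariant integrable complex structure compatible with $\om$.
\end{theorem}

The proof also settles the algebraic version of the question, with no projectivity assumption.

\begin{theorem}\label{t:ilinskii}
Let $X$ be a smooth connected complete complex variety of dimension $n$ with a semi-free algebraic $\C^*$-action whose fixed point set is finite. Then $X$ is $S^1$-equivariantly diffeomorphic to $(\PP^1)^n$ with the diagonal action.
\end{theorem}

Ilinskii \cite{Il} conjectured that such an $X$ is homeomorphic to $(\PP^1)^n$ and proved this for toric varieties; see also Masuda and Panov \cite{MP}. Recently \'Alvarez, Clarke and Gonz\'alez \cite{ACG} showed that a projective $X$ is algebraically isomorphic to $(\PP^1)^n$ if the generators $x_i$ of Theorem \ref{t:TW} below are nef. That hypothesis already fails for the Hirzebruch surface $\mathbb F_2$. We need no positivity and no larger torus.

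Our second main result shows that the K\"ahler condition cannot be dropped in any dimension above six.

\begin{theorem}\label{t:exotic}
Let $n\ge4$, and let $0<\la_1\le\dots\le\la_n$ satisfy $\la_1<\la_{n-2}$. There is an $M\in\SF$ with sizes $\la$ that is not homotopy equivalent to $(S^2)^n$.
\end{theorem}

\begin{corollary}
Every $M\in\SF$ is isomorphic to a product of spheres if and only if $n\le3$.
\end{corollary}

In these examples the action extends to an effective Hamiltonian action of a torus of dimension $n-1$. By Theorem \ref{t:kahler} they have no invariant K\"ahler structure.

The hypothesis of Theorem \ref{t:exotic} says that at least three sizes exceed the smallest one, so it holds for an open dense set of $\la$. In the first new dimension we prove that it is sharp whenever the sizes are multiples of the smallest one.

\begin{theorem}\label{t:sharp}
Let $0<\la_1\le\dots\le\la_4$ be integer multiples of $\la_1$. Every $M\in\SF[8]$ with sizes $\la$ is homotopy equivalent to $(S^2)^4$ if and only if $\la_1=\la_2$. In particular every monotone $M\in\SF[8]$ is homotopy equivalent to $(S^2)^4$.
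\end{theorem}

Apart from this theorem, we do not decide what happens for the exceptional sizes $\la_1=\la_{n-2}$. We also do not know whether the homotopy equivalence in Theorem \ref{t:sharp} can be improved to an isomorphism.

The proofs do not use the reduced spaces. For Theorems \ref{t:kahler} and \ref{t:ilinskii} we show that $X$ is a fibre bundle over $\PP^1$, and that a small change of the clutching function makes the bundle trivial. The counting in Lemma \ref{l:average} adapts the localisation argument of \cite{TW}. The vector fields of Lemma \ref{l:extend} are of the kind that appear on the Euler-symmetric varieties of Fu and Hwang \cite{FH}.

The manifolds of Theorem \ref{t:exotic} come from a non-trivial $S^2$-bundle over $(S^2)^3$. The closest earlier construction is that of Goertsches, Konstantis and Zoller \cite{GKZ}. They found a $T^3$-action on the non-trivial $S^2$-bundle over $S^6$, and pulled it back to $\C P^3$ to obtain Hamiltonian GKM manifolds with the same graph and different homotopy types. The idea of using this bundle is theirs. We use a base on which a circle acts semi-freely with isolated fixed points, and we give an explicit connection that yields the whole range of sizes. The connection was suggested by the paintings of Karshon and Tolman \cite{KT}. Theorem \ref{t:sharp} combines holomorphic spheres with real $K$-theory.

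\section{General Setting.}

We collect the results on which we rely. Throughout, $\sigma$ is the round area form of total area $1$ on $S^2$.

\begin{theorem}[\cite{Ha,TW}]\label{t:TW}
Let $M\in\SF$ have sizes $\la$. Then $M$ has the homotopy type of a CW complex with even cells, and there are classes $x_i\in H^2(M;\Z)$ such that
\[
H^*(M;\Z)=\Z[x_1,\dots,x_n]/(x_1^2,\dots,x_n^2),\qquad
c(TM)=\prod_i(1+2x_i),\qquad [\om]=\sum_i\la_ix_i .
\]
\end{theorem}

Let $A_1,\dots,A_n\in H_2(M;\Z)$ be the basis dual to the $x_i$.

\begin{theorem}[{\cite[Corollary 1.2]{G1}}]\label{t:QH}
In the quantum cohomology of $M$ we have $x_i*x_i=e^{A_i}$. In particular the genus zero Gromov--Witten invariant $\mathrm{GW}_{A_i}(x_i,x_i,\mathrm{pt})$ equals $1$.
\end{theorem}

We also need the coupling form of a sphere bundle; see \cite[Chapter 1]{GLS}.

\begin{lemma}\label{l:coupling}
Let $V$ be an oriented Euclidean bundle of rank $3$ over a symplectic manifold $(B,\om_B)$. Let $\nabla$ be a metric connection whose curvature is the cross product with $\Theta\in\Omega^2(B;V)$. The unit sphere bundle $\pi:S(V)\to B$ carries a closed $2$-form $\tau$, natural in $(V,\nabla)$, with the following properties. It restricts to $\sigma$ on the fibres, the horizontal spaces are $\tau$-orthogonal to the fibres, and on the horizontal space at $v$ it equals $-\frac1{4\pi}\langle\Theta,v\rangle$. Hence, for $c>0$, the form $\pi^*\om_B+c\tau$ is symplectic if and only if
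\[
\Omega_v=\om_B+\frac{c}{4\pi}\langle\Theta,v\rangle
\]
is non-degenerate for every unit vector $v$.
\end{lemma}

Finally, suppose that a connected complex Lie group acts holomorphically on a connected complex manifold with an open orbit. The infinitesimal action is then onto outside a proper analytic subset, whose complement is connected and is a union of open orbits. So \emph{the open orbit is unique and dense}.

\section{Determining the complex varieties.}\label{s:complex}

\subsection{Basic notations.}

Put $T=\C^*$. A variety $X$ is \textbf{admissible} if it is smooth, connected and complete, of dimension $n\ge1$, and carries an algebraic $T$-action with finite fixed point set $F$ and all weights $\pm1$. The varieties of Theorem \ref{t:ilinskii} are admissible. We fix an admissible $X$.

For $p\in F$ let $k(p)$ be the number of weights $-1$ at $p$, and put
\[
C_p=\{x\in X:\lim_{t\to0}t\cdot x=p\}.
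\]
By Bia\l ynicki-Birula \cite{BB}, the $C_p$ are locally closed, they partition $X$, and $C_p$ is equivariantly isomorphic to the positive weight space in $T_pX$. Thus there is exactly one point $o$ with $k(o)=0$, and $U=C_o$ is a dense open copy of $\C^n$ on which $t$ acts as the scalar $t$. The inverse action gives a point $o'$ with $k(o')=n$ and a dense open set $U'\cong\C^n$ around it, on which $t$ acts as $t^{-1}$. A closed invariant set that misses $p$ also misses $C_p$.

Since $X$ need not be projective, we cannot assume that the cells form a filtration. Still, the virtual Poincar\'e polynomial of $X$ is even, and it is the true one because $X$ is smooth and complete. So $H^{\rm odd}(X;\Q)=0$, and $H_T^*(X;\Q)$ injects into $H_T^*(F;\Q)$.

A function $\phi$ has \textbf{degree} $d$ if $\phi(t\cdot x)=t^d\phi(x)$. Near $p\in F$ we use holomorphic coordinates of degrees $\pm1$. An invariant divisor $E$ has a local equation at $p$ of a well defined degree, which we denote by $-w_E(p)$. For a suitable generator $u$ of $H^2(BT)$, the equivariant class of $E$ restricts to $w_E(p)u$ at every $p$. If $E$ is effective, then $w_E(o')\ge0$ is the degree of the homogeneous polynomial that defines $E\cap U'$.

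\begin{lemma}\label{l:average}
There are $\binom nk$ fixed points with $k(p)=k$. For an invariant divisor $E$, let $m_j(k)$ be the average of $w_E^j$ over these points. Then $m_j$ is a polynomial of degree at most $j$ on $\{0,\dots,n\}$.
\end{lemma}

\begin{proof}
Up to global signs, the equivariant Euler class and first Chern class of $X$ restrict at $p$ to $(-1)^{k(p)}u^n$ and $(n-2k(p))u$. The localisation formula gives
\[
\sum_{p\in F}(-1)^{k(p)}w_E(p)^jk(p)^r=0\qquad\text{for } j+r<n .
\]
The case $j=0$ determines the numbers of fixed points up to a common factor, and $o$ is unique. This proves the first claim. Consider now the non-degenerate pairing $\sum_k(-1)^k\binom nk f(k)g(k)$ of functions on $\{0,\dots,n\}$. The formula says that $m_j$ is orthogonal to the polynomials of degree less than $n-j$. For $j\le n$ their orthogonal complement consists of the polynomials of degree at most $j$. For $j>n$ there is nothing to prove.
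\end{proof}

Let $p_1,\dots,p_n$ be the points with $k(p)=1$, and let $D_i$ be the closure of $C_{p_i}$. The complement of the affine open set $U$ has pure codimension one, so it is $D_1\cup\dots\cup D_n$. The $D_i$ therefore generate $\mathrm{Pic}(X)$. They are independent in $H_{2n-2}(X;\Q)$, because the Borel--Moore group $H^{BM}_{2n-1}(U)$ vanishes. In particular homologous divisors are linearly equivalent.

Near $p_i$ choose coordinates $z,y_1,\dots,y_{n-1}$ of degrees $-1,1,\dots,1$ in which $D_i=\{z=0\}$. For $j\ne i$, a local equation of $D_j$ restricts on $\{z=0\}$ to a non-zero homogeneous polynomial in $y$. Hence
\begin{equation}\label{eq:w}
w_{D_i}(o)=0,\qquad w_{D_i}(p_i)=1,\qquad w_{D_j}(p_i)\le0\quad(j\neq i),
\end{equation}
and the last inequality is an equality if and only if $p_i\notin D_j$.

\begin{lemma}\label{l:order}
The points $p_i$ can be numbered so that $p_i\notin D_j$ whenever $i<j$.
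\end{lemma}

\begin{proof}
Otherwise there is a non-empty set $S$ of indices such that each $p_i$ with $i\in S$ lies on some $D_j$ with $j\in S\setminus\{i\}$. In particular $n\ge2$. Put $E=\sum_{j\in S}D_j$. By \eqref{eq:w}, $w_E(o)=0$ and $w_E(p_i)\le0$ for all $i$. Since $m_1$ is linear,
\[
0\le w_E(o')=m_1(n)=n\,m_1(1)\le0 .
\]
So $w_E$ vanishes at $o$, at $o'$ and at every $p_i$. The polynomial $m_2$ then vanishes at $0$, $1$ and $n$, so it is zero. Thus $w_E=0$ and $E$ is rationally null-homologous. This contradicts the independence of the $D_i$.
\end{proof}

We keep this numbering from now on.

\subsection{Automorphisms.}

Let $G$ be the identity component of the complex Lie group $\mathrm{Aut}(X)$.

\begin{lemma}\label{l:extend}
The constant vector fields on $U$, and those on $U'$, extend holomorphically to $X$. Hence $G$ contains the translations of $U$ and of $U'$.
\end{lemma}

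\begin{proof}
By symmetry it is enough to treat a constant field $v$ on $U$. It is a rational vector field with poles only on the $D_i$, and it lowers degrees by one. Suppose that it has no pole along $D_j$ for $j<i$. By Lemma \ref{l:order}, near $p_i$ it is holomorphic outside $\{z=0\}$. The functions $v(z)$ and $v(y_a)$ have degrees $-2$ and $0$. But a Laurent monomial $z^{-r}y^\alpha$ with $r\ge1$ has degree $r+|\alpha|\ge1$. So $v$ has no pole along $D_i$, and we conclude by induction on $i$.
\end{proof}

\begin{lemma}\label{l:inversion}
There is an element $\iota\in G$ that exchanges $o$ and $o'$ and satisfies $\iota t\iota^{-1}=t^{-1}$ for all $t\in T$.
\end{lemma}

\begin{proof}
The coordinates at $o'$ have degree $-1$, so a vector field that lowers degrees vanishes at $o'$. Thus the translations of $U$ fix $o'$, and likewise those of $U'$ fix $o$. It follows that the $G$-orbits of $(o,o')$ and $(o',o)$ in $X\times X$ are open. They therefore coincide, and some $\iota\in G$ exchanges $o$ and $o'$.

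Let $\Xi$ be the generator of the $T$-action. Its linear parts at $o$ and $o'$ are $\mathrm{id}$ and $-\mathrm{id}$. So $\iota_*\Xi+\Xi$ has vanishing $1$-jets at both points, and so does each of its weight components. A non-zero component would have to raise degrees, by the condition at $o$, and to lower them, by the condition at $o'$. Hence $\iota_*\Xi=-\Xi$.
\end{proof}

\subsection{The fibration over the line.}

For the rest of this section we assume $n\ge2$, and we put $D=D_n$.

\begin{proposition}\label{p:pencil}
The set $D\cap U'$ is the kernel of a linear form $\ell$ on $U'$. The rational function $h=1/\ell$ is a morphism $X\to\PP^1$ with polar divisor $D$.
\end{proposition}

\begin{proof}
Put $w=w_D$. By \eqref{eq:w} and Lemma \ref{l:order}, $w(o)=0$ and $w(p_i)=\delta_{in}$. So $m_1(k)=k/n$ and $w(o')=1$, which is the first claim. The polynomials $m_2$ and $m_1$ agree at $0$, $1$ and $n$, so they are equal. Hence $\sum_p(w(p)^2-w(p))=0$, and the integer valued function $w$ takes only the values $0$ and $1$. The equivariant class $a$ of $D$ thus satisfies $a(a-u)=0$, and therefore
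\begin{equation}\label{eq:square}
[D]^2=0\quad\text{in }H^4(X;\Q).
\end{equation}

The closure $D'$ of $\{\ell=1\}\subset U'$ is the image of $D$ under a translation in $G$. So $D'-D$ is the divisor of a rational function. Restricting to $U'$, we see that this function is a constant multiple of $(\ell-1)/\ell=1-h$. Hence the polar divisor of $h$ is exactly $D$. Its zero divisor $D_0$ is invariant, is linearly equivalent to $D$, and does not contain $D$. It remains to show that the closed invariant set $Z=D\cap D_0$ is empty.

The points $o,p_1,\dots,p_{n-1}$ are not on $D$. At $p_n$ the function $zh$ is a local equation of $D_0$. It has degree $0$ and does not vanish identically on $\{z=0\}$, so it is a non-zero constant there. Thus $p_n\notin Z$, and $Z$ misses $U$ and all the cells $C_{p_i}$.

Filter $X\setminus Z$ by the closed subsets $S_i=(D_i\cup\dots\cup D_n)\setminus Z$, with $S_{n+1}=\emptyset$. The complement of $S_1$ is $U\cong\C^n$. By Lemma \ref{l:order}, $S_i\setminus S_{i+1}$ contains $C_{p_i}\cong\C^{n-1}$ as an open subset, and the rest of it has complex dimension at most $n-2$. None of these pieces has Borel--Moore homology in degree $2n-3$. So $H^{BM}_{2n-3}(X\setminus Z)=0$, and $H_{2n-4}(Z;\Q)$ injects into $H_{2n-4}(X;\Q)$. Now $Z$ has pure codimension two, and the cycle $D\cdot D_0$ is the sum of its components with positive multiplicities. This cycle is null-homologous by \eqref{eq:square}. Hence $Z=\emptyset$.
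\end{proof}

Put $X_0=h^{-1}(0)$ and $X_\infty=D$, so that $o\in X_0$ and $o'\in X_\infty$. The function $h$ is regular of degree $1$ on $U$, so it is a non-zero linear form there. Choose constant vector fields $e$ on $U$ and $f$ on $U'$ with $e(h)=1$ and $f(\ell)=1$. These identities extend over $X$, and the flows give biholomorphisms
\begin{equation}\label{eq:charts}
\begin{aligned}
\C\times X_0&\longrightarrow X\setminus X_\infty,& (a,x)&\longmapsto\exp(ae)x,\\
\C\times X_\infty&\longrightarrow X\setminus X_0,& (b,x)&\longmapsto\exp(bf)x .
\end{aligned}
\end{equation}
They are equivariant for the actions $(ta,t\cdot x)$ and $(t^{-1}b,t\cdot x)$. So $h$ is a fibre bundle whose fibres are isomorphic to the irreducible variety $D$. In particular $X_0$ is admissible of dimension $n-1$.

Let $K$ be the identity component of $\mathrm{Aut}(X_0)$. We use the same symbol for $a\in T$ and for its image in $K$. For $g\in K$, let $X(g)$ be the $T$-manifold obtained from two copies of $\C\times X_0$, with the two actions above, by the gluing
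\[
(a,x)\sim(a^{-1},\,aga^{-1}x),\qquad a\ne0 .
\]
The $X(g)$ form a holomorphic family over $K$, and $X(1)=\PP^1\times X_0$ with the diagonal action.

\begin{lemma}\label{l:clutch}
$X$ is equivariantly biholomorphic to $X(g)$ for some $g\in K$.
\end{lemma}

\begin{proof}
Since the fibres of $h$ are connected, they form the complete linear system $|D|$. So $G$ permutes them, and it acts transitively on $\PP^1$ by \eqref{eq:charts}. The stabiliser $G_0$ of $0$ is connected, because $\PP^1$ is simply connected.

Let $\iota\in G$ and $\iota_0\in K$ be given by Lemma \ref{l:inversion} for $X$ and for $X_0$. Then $\psi=\iota\iota_0:X_0\to X_\infty$ is an equivariant biholomorphism. Use it to identify $X_\infty$ with $X_0$ in \eqref{eq:charts}. Over $a=1$ the transition map between the two charts is
\[
g=\iota_0^{-1}\circ\big(\iota^{-1}\exp(-f)\exp(e)\big)\big|_{X_0}.
\]
The element in parentheses lies in $G_0$, so $g\in K$. By equivariance the transition map over any $a\neq0$ is $aga^{-1}$.
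\end{proof}

\begin{lemma}\label{l:generic}
For $g$ in a dense subset of $K$, the manifold $X(g)$ is equivariantly biholomorphic to $\PP^1\times X_0$.
\end{lemma}

\begin{proof}
Let $P^+$ and $P^-$ be the connected subgroups of $K$ whose Lie algebras are the sums of the non-negative and of the non-positive weight spaces of $T$. The map $a\mapsto aga^{-1}$ extends holomorphically over $0$ if $g\in P^+$, and over $\infty$ if $g\in P^-$. The set $P^-P^+$ is an open orbit of $P^-\times P^+$ in $K$, so it is dense. If $g=g^-g^+$, the equivariant changes of coordinates
\[
(a,x)\mapsto(a,\,ag^+a^{-1}x),\qquad (b,x)\mapsto(b,\,b^{-1}(g^-)^{-1}b\,x)
\]
in the two charts carry $X(g)$ to $X(1)$.
\end{proof}

The equivariant Ehresmann theorem shows that the family $X(g)$ is locally trivial as a family of smooth $S^1$-manifolds. The last two lemmas thus give the main result of this section.

\begin{theorem}\label{t:deform}
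The complex structure of $X$ can be approximated, in the $C^\infty$ topology, by $S^1$-invariant complex structures $J'$ such that $(X,J')$ is $S^1$-equivariantly biholomorphic to $\PP^1\times X_0$. Here $X_0$ is an admissible variety of dimension $n-1$.
\end{theorem}

\section{Eight dimensional case.}

\subsection{A twisted sphere bundle.}\label{ss:bundle}

Fix $0<c<b_3\le b_2\le b_1$. Let $(B,\om_B)$ be the product of three spheres of areas $b_1,b_2,b_3$, with its standard $T^3$-action and action-angle coordinates $\mu_i\in[0,b_i]$, $\theta_i\in\R/\Z$. Put
\[
s=\mu_1,\qquad y=(y_1,y_2)=(\mu_2-\mu_1,\ \mu_3-\mu_1),\qquad \theta=\theta_1+\theta_2+\theta_3 .
\]
We regard $y$ as a complex number. In these coordinates
\begin{equation}\label{eq:omB}
\om_B=ds\wedge d\theta+dy_1\wedge d\theta_2+dy_2\wedge d\theta_3 .
\end{equation}
Choose $\eps>0$ with $c<b_3-3\eps$, and let $\Delta$ be the open disc of radius $\eps/2$ about $y^0=(\eps,2\eps)$. Where $y\in\Delta$ we have $\mu_1<\mu_2<\mu_3$, and $s$ ranges over $[0,b_3-y_2]$. So in this region the only extreme values taken by the $\mu_i$ are $\mu_1=0$ and $\mu_3=b_3$. The second occurs only for $s>b_3-3\eps$.

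Choose a smooth function $\rho\ge0$ with compact support in $\Delta$ and $\rho(y^0)>0$. Cover $B$ by the invariant open sets
\[
O_0=B\setminus\{y\in\supp\rho,\ \mu_3=b_3\},\qquad O_1=\{y\in\Delta,\ \mu_1>0\}.
\]
Let $P\to B$ be the principal $\Sp(1)$-bundle whose transition function on $O_0\cap O_1$ is the unit quaternion
\[
q=\frac{y-y^0+\rho(y)e^{2\pi i\theta}j}{|y-y^0+\rho(y)e^{2\pi i\theta}j|}.
\]
This is smooth, because $\rho$ vanishes near the points of $O_0\cap O_1$ where $\theta$ is undefined. Let $V$ be the associated bundle with fibre $\mathrm{Im}\,\HH$. Its fibre coordinates on $O_0$ and $O_1$ are related by $v_0=qv_1q^{-1}$. Let $\pi:Q\to B$ be its unit sphere bundle.

Let $R(t)$ denote conjugation by $e^{\pi it}$, which is the rotation about $i$ through the angle $2\pi t$. We have
\begin{equation}\label{eq:q}
q=e^{\pi i\theta}g(y)e^{-\pi i\theta},\qquad\text{where } g=q|_{\theta=0}.
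\end{equation}
Hence the $T^3$-action lifts to $V$, with $(t_1,t_2,t_3)$ acting on both $v_0$ and $v_1$ by $R(t_1+t_2+t_3)$. We let $S^1$ act on $Q$ through $t\mapsto(t,t,-t)$. This circle acts semi-freely on $B$ with eight fixed points, and it rotates the fibre over each of them once. So it acts semi-freely on $Q$ with sixteen fixed points.

\begin{proposition}\label{p:form}
There is a $T^3$-invariant symplectic form on $Q$ for which $Q\in\SF[8]$ has sizes $c,b_3,b_2,b_1$.
\end{proposition}

\begin{proof}
Let $\nabla^0$ be the trivial connection in the coordinate $v_0$. Where $y\in\Delta\setminus\supp\rho$ we have $q=e^{i\varphi}$ with $\varphi=\arg(y-y^0)$. There $\nabla^0=d+2\,d\varphi\;i\times$ in the coordinate $v_1$. Choose a $1$-form $\beta$ on $\Delta$ equal to $2\,d\varphi$ outside $\supp\rho$, and put $\nabla^1=d+\beta\;i\times$ in the coordinate $v_1$ on $O_1$.

Since $c<b_3-3\eps$, there is a smooth function $\chi(s)$ such that
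\[
\chi=0\text{ near }0,\qquad \chi=1\text{ for } s\ge b_3-3\eps,\qquad 0\le\chi'<1/c .
\]
Put $\nabla=(1-\chi)\nabla^0+\chi\nabla^1$ on $O_1$, and $\nabla=\nabla^0$ elsewhere. This is a smooth $T^3$-invariant metric connection. It equals $\nabla^0$, and so is flat, where $y\notin\supp\rho$.

We compute its curvature $\Theta$ where $y\in\Delta$ and $0<s<b_3-y_2$. Use the fibre coordinate $v=R(-\theta)v_0$. By \eqref{eq:q}, $v_1=R(\theta)(g^{-1}vg)$. In this coordinate
\[
\nabla^0=d+2\pi\,d\theta\;i\times,\qquad \nabla^1=d+\big(2\pi\,d\theta\;m(y)+\gamma\big)\times,
\]
where $m=gig^{-1}$ is a unit vector and $\gamma$ is a vector valued $1$-form on $\Delta$. Thus $\Theta$ involves only $ds,d\theta,dy_1,dy_2$, and
\[
\Theta\equiv2\pi\chi'(s)\,(m-i)\,ds\wedge d\theta\pmod{dy_1,\,dy_2}.
\]
In the form $\Omega_v$ of Lemma \ref{l:coupling}, the differentials $d\theta_2$ and $d\theta_3$ occur only in the last two terms of \eqref{eq:omB}. Both terms must therefore be used in $\Omega_v^3$, and we get
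\[
\Omega_v^3=\Big(1+\frac c2\,\chi'(s)\,\langle m-i,v\rangle\Big)\,\om_B^3 .
\]
The factor is at least $1-c\max\chi'>0$. This bound on $\Omega_v^3/\om_B^3$ now holds on a dense subset of $Q$, hence everywhere. So $\pi^*\om_B+c\tau$ is an invariant symplectic form.

Over $\{y\notin\supp\rho\}$, the symplectic $S^1$-manifold $Q$ agrees with the product $B\times(S^2,c\sigma)$. This region of $B$ contains the twelve spheres on which two of the $\mu_i$ are extreme. Their union is connected and contains the fixed points. So the critical values and indices of $Q$ are those of the product.
\end{proof}

\begin{proposition}\label{p:nontrivial}
The bundle $P$ is pulled back from $S^6$, and it is not trivial.
\end{proposition}

\begin{proof}
The function $\zeta=\sqrt{b_3-\mu_3}\,e^{2\pi i\theta}$ is smooth on $O_1$. The map $\Psi=y-y^0+\zeta j:O_1\to\HH$ vanishes transversally along the torus
\[
\Sigma=\{y=y^0,\ \mu_3=b_3\}.
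\]
On $O_0\cap O_1$ the linear homotopy from the numerator of $q$ to $\Psi$ avoids $0$. So $P$ is the pull-back of the Hopf bundle by the Pontryagin--Thom map $B\to S^4=\HH P^1$ of $\Sigma$, framed by $d\Psi$.

The torus $\Sigma$ lies in the open ball where all $\mu_i>0$, which has the complex coordinates $\sqrt{b_i-\mu_i}\,e^{2\pi i\theta_i}$. Hence the Pontryagin--Thom map factors through the collapse $B\to S^6$. In these coordinates the group $T_0=\{t_1+t_2+t_3=0\}$ acts as the maximal torus of $SU(3)$. It preserves $\Psi$, and $\Sigma$ is a free orbit. An invariant frame of $T\Sigma$, followed by the normal framing, thus differs from a constant frame of $\C^3$ by the inclusion $T_0\to SU(3)$. This inclusion is null-homotopic, since $SU(3)$ is $2$-connected. So $\Sigma$ is the torus with its Lie group framing, and it represents the generator $\eta^2$ of $\pi_6(S^4)=\Z/2$.

The inclusion $S^4\subset B\Sp(1)$ sends $\eta^2$ to the generator of $\pi_6(B\Sp(1))=\pi_5(S^3)=\Z/2$. The attaching map of the top cell of $B=(S^2)^3$ has null-homotopic suspension. By the Puppe sequence, $\pi_6(B\Sp(1))$ injects into $[B,B\Sp(1)]$. Hence $P$ is not trivial.
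\end{proof}

\subsection{Holomorphic spheres of least area.}\label{ss:spheres}

In this subsection $M\in\SF[8]$ has $\la_1=\la_2$, and all its sizes are integer multiples of $\la_1$. Let $L_k$ be the complex line bundle with $c_1(L_k)=x_k$. Let $E_k=L_k\otimes_\C\HH$ be the associated quaternionic line bundle, which is $L_k\oplus L_k^{-1}$ as a complex bundle. Our aim is to show that every $E_k$ is trivial.

Fix $j\in\{1,2\}$. By Theorem \ref{t:TW}, $c_1(A_j)=2$ and $A_j$ has the least positive area of any homology class. So holomorphic spheres in class $A_j$ are simple and do not bubble. For a generic compatible almost complex structure, which need not be invariant, their moduli space $N$ is a closed oriented $6$-manifold \cite{MS}. Let $\pi:\Uu\to N$ be the universal curve, a $\PP^1$-bundle. The evaluation map $\ev:\Uu\to M$ has degree $1$, by Theorem \ref{t:QH} and the divisor axiom.

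\begin{lemma}\label{l:spin}
There are quaternionic line bundles $W_k$ on $N$ with $\ev^*E_k\cong\pi^*W_k$, and $\Uu=\PP(W_j)$. The manifold $N$ and the vertical tangent bundle of $\pi$ are spin.
\end{lemma}

\begin{proof}
For $k\ne j$ the bundle $\ev^*L_k$ has degree $0$ on the fibres. So it equals $\pi^*K_k$ for a line bundle $K_k$, and we take $W_k=K_k\otimes_\C\HH$. The bundle $\ev^*L_j$ has degree $1$ on the fibres. So $\Uu=\PP(W)$ for a complex bundle $W$ of rank two, with tautological bundle $\ev^*L_j^{-1}$. Comparing the projective bundle relation with $x_j^2=0$ gives $c_1(W)=0$. Thus $W$ has the structure of a quaternionic line bundle $W_j$, and $\pi^*W_j\cong\ev^*E_j$. The vertical tangent bundle is $\ev^*L_j^2$, which is spin.

The group $K(M)$ is torsion free, so Theorem \ref{t:TW} gives $TM=\sum_kL_k^2$ in $K(M)$. The kernels of the linearised Cauchy--Riemann operators form the bundle $TN\oplus\mathfrak{sl}(W)$. These operators are onto, and they are homotopic to complex linear ones on $\ev^*TM$. Hence $TN$ is stably the real bundle underlying
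\[
\mathrm{Sym}^2W^*+\sum_{k\ne j}K_k^2-\mathfrak{sl}(W).
\]
The first Chern class of this element is $2\sum_{k\neq j}c_1(K_k)$, so $N$ is spin.
\end{proof}

We use real $K$-theory with its skeletal filtration. Recall that $KO^{-2}(\mathrm{pt})=\Z/2$ is generated by the image of the stable class $\eta^2$. The spin structures give a push-forward $\pi_!:KO^*(\Uu)\to KO^{*-2}(N)$, and integrals over $\Uu$ and $N$.

\begin{lemma}\label{l:stable}
The classes $e_i=[E_i]-[\HH]$ vanish in $KSp(M)=KO^4(M)$. The map $\pi^*$ is injective on $KO^*(N)$.
\end{lemma}

\begin{proof}
Consider the Atiyah--Hirzebruch spectral sequence of $M$. For degree reasons the only differential that can be non-zero on $x_k$ is $d_2x_k=Sq^2x_k$, which vanishes because $x_k^2=0$. So the sequence collapses. Lift $x_k$ to a class $\xi_k\in KO^2(M)$ of filtration $2$. The products $\xi_I=\prod_{k\in I}\xi_k$, for $I\subset\{1,2,3,4\}$, form a basis over $KO^*(\mathrm{pt})$. Each $\xi_k^2$ has filtration greater than $4$.

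The complexification of $e_i$ is $L_i+L_i^{-1}-2$, which is zero because its Chern character is. Complexification is injective on the infinite cyclic coefficient groups, so
\[
e_i=\eta^2\sum_{|I|=3}\epsilon_I\,\xi_I,\qquad\epsilon_I\in\Z/2 .
\]
Fix $I$, and let $k$ be the index not in $I$. The set $I$ contains $1$ or $2$, so we may use the moduli space with $j\in I$. We have $e_i\xi_k=\epsilon_I\eta^2\xi_1\xi_2\xi_3\xi_4$. Since $\ev$ has degree $1$,
\begin{equation}\label{eq:integral}
\int_\Uu\ev^*(e_i\xi_k)=\epsilon_I\eta^2 .
\end{equation}

The class $\nu_l=\pi_!\ev^*\xi_l\in KO^0(N)$ has rank $\pm x_l(A_j)$. So $\nu_j$ is a unit, while $\nu_k$ has filtration at least $1$. The formula $\pi_!(\pi^*a\cdot\ev^*\xi_j)=a\nu_j$ shows that $\pi^*$ is injective.

By Lemma \ref{l:spin}, $\ev^*e_i=\pi^*e'$ for some $e'\in KO^4(N)$. The class $\ev^*(e_i\xi_j)$ has filtration $8$, so it is supported at finitely many points. Its push-forward $e'\nu_j$ then has filtration $6$, and hence so does $e'$. Thus $\pi_!\ev^*(e_i\xi_k)=e'\nu_k$ has filtration at least $7$, and it vanishes on the $6$-manifold $N$. By \eqref{eq:integral}, $\epsilon_I=0$.
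\end{proof}

\begin{proposition}\label{p:trivial}
Every $E_i$ is trivial.
\end{proposition}

\begin{proof}
The map $B\Sp(1)\to B\Sp$ is $7$-connected. So a stably trivial quaternionic line bundle on a complex of dimension at most $6$ is trivial. By Lemmas \ref{l:spin} and \ref{l:stable}, all the $W_k$ are trivial. Hence $\Uu=N\times S^2$ and $\ev^*E_i$ is trivial.

For the same reason $E_i$ is trivial on the $6$-skeleton of $M$. So it is pulled back, by the collapse $M\to S^8$, from a bundle with clutching class $\gamma\in\pi_7(S^3)$. This group is $\Z/2$. Its generator $\nu'\eta$ has James--Hopf invariant $\eta^2\in\pi_7(S^5)$ \cite[Chapter V]{To}. Suppose that $\gamma\neq0$.

Choose a component $N'$ of $N$ such that $\ev$ has odd degree on $N'\times S^2$. Then the bundle with clutching class $\gamma$ becomes trivial when pulled back by the collapse $N'\times S^2\to S^8$. Let $N_0$ be the complement of an open ball in $N'$, and let $\phi:S^5\to N_0$ be its boundary. Triviality means that there is a map
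\[
\Phi:(N'\times *)\cup(N_0\times S^2)\longrightarrow S^3
\]
whose composite with the attaching map of the top cell is $\gamma$. Choose a base point $*\in N_0$. The map $(a,b)\mapsto\Phi(a,*)\Phi(*,*)^{-1}\Phi(*,b)$ is defined on all of $N'\times S^2$. Dividing $\Phi$ by it in the group $S^3$, we may assume that $\Phi=1$ on $N'\vee S^2$. Then $\Phi$ descends to the double suspension $S^2\wedge N_0$, and $\gamma=\Phi\circ(S^2\wedge\phi)$.

The James--Hopf invariant commutes with precomposition by a suspension. So we obtain a map $H(\Phi):S^2\wedge N_0\to S^5$ with $H(\Phi)\circ(S^2\wedge\phi)=\eta^2$. Pulling back the generator of $\widetilde{KO}{}^5(S^5)$, we get a class in $KO^3(N_0)$ whose integral over $\partial N_0$ is $\eta^2\ne0$. This is impossible, because $N_0$ is a compact spin manifold. Hence $\gamma=0$.
\end{proof}

\section{Proofs of the main theorems.}

\begin{proof}[Proof of Theorem \ref{t:ilinskii}]
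An admissible curve is $\PP^1$ with the standard action. The general case follows from Theorem \ref{t:deform} by induction on $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:kahler}]
The product $Y^n(\la)$ has an invariant K\"ahler structure. Conversely, let $J$ be an invariant integrable complex structure compatible with $\om$. The circle action extends to a holomorphic $\C^*$-action with weights $\pm1$.

A holomorphic $2$-form on $M$ is determined by its cohomology class, so it is invariant. It then vanishes near the minimum, where all weights have the same sign. Thus $h^{2,0}=0$, and $M$ is projective by Kodaira's theorem. Since $H^1(M;\R)=0$, the action preserves the isomorphism class of a very ample line bundle. So it is induced by a holomorphic homomorphism $\C^*\to PGL_N(\C)$, and it is algebraic. Therefore $M$ is admissible.

It now suffices to prove the following claim. \emph{If an $S^1$-invariant symplectic form $\om$ tames the complex structure of an admissible variety $X$, then $(X,\om)$ is isomorphic to a product of spheres with the diagonal action.} The areas of the factors are then the sizes of $M$.

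For $n=1$ the claim is Moser's lemma. For $n\ge2$, taming is an open condition, so $\om$ tames one of the structures $J'$ of Theorem \ref{t:deform}. We may thus assume that $X=\PP^1\times X_0$. Let $\om_0$ be the restriction of $\om$ to $\{0\}\times X_0$, and let $a>0$ be the area of $\PP^1\times\{\mathrm{pt}\}$. The invariant form $a\sigma\oplus\om_0$ also tames the product complex structure, and it is cohomologous to $\om$ by the K\"unneth formula. The segment between the two forms consists of invariant symplectic forms, so they are isomorphic by the equivariant Moser lemma. Since $\om_0$ tames the complex structure of $X_0$, the claim follows by induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:exotic}]
Apply \S\ref{ss:bundle} with $c=\la_1$ and $(b_3,b_2,b_1)=(\la_{n-2},\la_{n-1},\la_n)$. Let $M$ be the product of $Q$ with $n-4$ spheres of areas $\la_2,\dots,\la_{n-3}$. By Proposition \ref{p:form}, $M\in\SF$ has sizes $\la$.

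Let $E\to B$ be the quaternionic line bundle associated with $P$. Then $Q=\PP(E)$, and $\pi^*E=L\otimes_\C\HH$ for the tautological line bundle $L$. The class $x=c_1(L)$ has degree $\pm1$ on the fibres. It satisfies $x^2=-\pi^*c_2(E)=0$, because $P$ is pulled back from $S^6$.

Suppose that $M$ is homotopy equivalent to $(S^2)^n$. A primitive class of square zero in $H^2((S^2)^n;\Z)$ is, up to sign, one of the standard generators. So $x$ is the pull-back of a generator under a map $f:Q\to S^2$. This has two consequences. First, $\pi^*E$ is pulled back from $S^2$, so it is trivial. Second, $(\pi,f):Q\to B\times S^2$ is a cohomology isomorphism of simply connected manifolds, so $\pi$ has a section up to homotopy. Together these show that $E$ is trivial, contrary to Proposition \ref{p:nontrivial}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sharp}]
If $\la_1<\la_2$, Theorem \ref{t:exotic} gives a manifold that is not homotopy equivalent to $(S^2)^4$. Suppose that $\la_1=\la_2$. By Proposition \ref{p:trivial}, each $L_i$ is a subbundle of a trivial complex bundle of rank two. This gives maps $f_i:M\to\PP^1$ that pull back a generator to $x_i$. By Theorem \ref{t:TW}, the map $(f_1,\dots,f_4):M\to(S^2)^4$ is a cohomology isomorphism of simply connected manifolds. It is therefore a homotopy equivalence. Finally, $M$ is monotone exactly when all its sizes are equal, again by Theorem \ref{t:TW}.
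\end{proof}

\begin{thebibliography}{99}

\bibitem{ACG} D. \'Alvarez, A. Clarke and E. Gonz\'alez, \emph{Nef Hattori classes and products of projective lines}, arXiv:2610.12683.

\bibitem{BB} A. Bia\l ynicki-Birula, \emph{Some theorems on actions of algebraic groups}, Ann. of Math. 98 (1973), 480--497.

\bibitem{FH} B. Fu and J.-M. Hwang, \emph{Euler-symmetric projective varieties}, Algebr. Geom. 7 (2020), 377--389.

\bibitem{GKZ} O. Goertsches, P. Konstantis and L. Zoller, \emph{GKM manifolds are not rigid}, Algebr. Geom. Topol. 22 (2022); arXiv:2007.13620.

\bibitem{G1} E. Gonz\'alez, \emph{Quantum cohomology and $S^1$-actions with isolated fixed points}, Trans. Amer. Math. Soc. 358 (2006), 2927--2948; numbering as in arXiv:math/0310114.

\bibitem{G2} E. Gonz\'alez, \emph{Classifying semi-free Hamiltonian $S^1$-manifolds}, Int. Math. Res. Not. (2011), 387--418.

\bibitem{GLS} V. Guillemin, E. Lerman and S. Sternberg, \emph{Symplectic fibrations and multiplicity diagrams}, Cambridge University Press, 1996.

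\bibitem{Ha} A. Hattori, \emph{Symplectic manifolds with semi-free Hamiltonian $S^1$-action}, Tokyo J. Math. 15 (1992), 281--296.

\bibitem{Il} D. G. Ilinskii, \emph{Almost free action of the one-dimensional torus on a toric variety}, Sb. Math. 197 (2006).

\bibitem{K} Y. Karshon, \emph{Periodic Hamiltonian flows on four dimensional manifolds}, Mem. Amer. Math. Soc. 141 (1999), no. 672.

\bibitem{KT} Y. Karshon and S. Tolman, \emph{Classification of Hamiltonian torus actions with two-dimensional quotients}, Geom. Topol. 18 (2014), 669--716.

\bibitem{KW} L. Kessler and N. Wardenski, \emph{On isomorphisms of semi-free Hamiltonian $S^1$-manifolds and fixed point data}, arXiv:2505.14000.

\bibitem{MP} M. Masuda and T. Panov, \emph{Semifree circle actions, Bott towers, and quasitoric manifolds}, Sb. Math. 199 (2008), 1201--1223.

\bibitem{MS} D. McDuff and D. Salamon, \emph{$J$-holomorphic curves and symplectic topology}, 2nd ed., American Mathematical Society, 2012.

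\bibitem{To} H. Toda, \emph{Composition methods in homotopy groups of spheres}, Princeton University Press, 1962.

\bibitem{TW} S. Tolman and J. Weitsman, \emph{On semifree symplectic circle actions with isolated fixed points}, Topology 39 (2000), 299--309.

\end{thebibliography}

\end{document}
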